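\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thm-others}{Theorem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\slk}{sl}

\title[Real points and tangencies of complex curves]{Zeros of polyanalytic polynomials, real points and tangencies of complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any real algebraic surface the real part of a complex curve $C$, not necessarily defined over $\RR$, has at most $2b_1(C)+O(\deg C)$ connected components. In particular, the maximal number of isolated zeros of a polynomial in $z$ and $\ol z$ is governed by the area of its Newton polygon. We also bound the total tangency of two curves linearly in their Betti numbers and degrees. These results come from an inequality between self-intersection, genus and area that holds in every closed oriented four-manifold.
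\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{polyanalytic polynomial} is a function of the form $F(z,\ol z)$, where $F\in\CC[z,w]$. The best known examples are the \emph{harmonic polynomials}
$$h(z)=p_n(z)+\ol{q_m(z)},\qquad \deg p_n=n>m=\deg q_m .$$
The problem of counting their zeros goes back to Sheil-Small and Wilmshurst. B\'ezout's theorem gives the bound $n^2$ \cite{Wil}, and for $m=1$ complex dynamics gives a bound that is linear in $n$ \cite{KS,KN}. Examples with many zeros were constructed in \cite{LLL} and by Khavinson, Lee and Saez \cite{KLS}. Whether the growth is linear for every fixed $m$ was decided recently \cite{LRZ}.

\begin{thm-others}[Lundberg, Rosen, Zhang]
If $F$ has bidegree $(n,m)$ with $n>m\geq1$, and $F(z,\ol z)$ has finitely many zeros, then it has at most $(4m+1)n-5m$ of them.
\end{thm-others}

This is a case of a general question. Let $X$ be a smooth connected complex projective surface with an antiholomorphic involution $\sigma$, and let $\RR X$ be the fixed set of $\sigma$. We call $X$ a \emph{real surface}. Curves will be reduced, and degrees refer to a fixed projective embedding. \emph{How many real points can a complex curve $C\subset X$ have?} The zeros of $F(z,\ol z)$ correspond to $X=\PP^1\times\PP^1$, $\sigma(z,w)=(\ol w,\ol z)$ and $C=\{F=0\}$.

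Let $C$ be irreducible. If $\sigma C=C$, Harnack's inequality bounds the number of components of $C\cap\RR X$ by the topology of $C$. If $\sigma C\neq C$, the real points lie in $C\cap\sigma C$, so there are at most $C\cdot\sigma C$ of them. That bound is quadratic in the degree and can be far larger than the Betti numbers of $C$; see \cite{FS,BDIM} for examples and related estimates. The proof in \cite{LRZ} improves on it because, in their case, $X/\sigma$ is the projective plane, where the Thom conjecture \cite{KM} applies. No such genus bound is available in the quotient of a general real surface.

Our first theorem shows that a Harnack inequality nevertheless holds for all curves on all real surfaces. We write $b_0$ and $b_1$ for Betti numbers.

\begin{thm}\label{thm:1}
For every real surface $X$ there is a constant $c$ such that every complex curve $C\subset X$ satisfies
$$b_0(C\cap\RR X)\leq 2\,b_1(C)+c\deg C .$$
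\end{thm}

Our next theorem is an analogue of Kushnirenko's theorem for polyanalytic polynomials. For a convex lattice polygon $\Delta$, let $Z_\Delta$ be the maximal number of isolated zeros of $F(z,\ol z)$ in $\CC\setminus\{0\}$, over all $F$ with Newton polygon $\Delta$.

\begin{thm}\label{thm:2}
There is an absolute constant $c$ such that, for every $\Delta$ of width $n$ and height $m$,
$$\Area(\Delta)-(n+m)\ \leq\ Z_\Delta\ \leq\ 4\Area(\Delta)+c\,(n+m).$$
\end{thm}

The third theorem involves no real structure. The \emph{total tangency} of two distinct irreducible curves is
$$\tau(C,C')=\sum_x\big((C\cdot C')_x-1\big),$$
where $x$ runs over the common points at which both curves are smooth.

\begin{thm}\label{thm:3}
For every smooth connected complex projective surface $X$ there is a constant $c$ such that any two distinct irreducible curves in $X$ satisfy
$$\tau(C,C')\leq b_1(C)+b_1(C')+c\,(\deg C+\deg C').$$
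\end{thm}

The upper bounds in these three theorems are proved in Section \ref{sec:proofs}, and the lower bound in Section \ref{sec:examples}.

\medskip
\noindent{\it Remark.}
\begin{itemize}
\item[(i)] The factor $2$ in Theorem \ref{thm:1} and the factor $4$ in Theorem \ref{thm:2} cannot be lowered, see Section \ref{sec:examples}. We do not determine the best constants $c$.

\item[(ii)] A smooth irreducible curve in $\CC^2$ of genus $g$ and degree $d$ has a projective closure with $b_1\leq 2g+d$. It therefore has at most $4g+O(d)$ isolated points in $\RR^2$, in place of B\'ezout's $d^2$.

\item[(iii)] Newton polygons were brought into the problem in \cite{KLS}, through Bernstein's theorem \cite{Ber}. Applied to $F$ and its conjugate, that theorem gives the \emph{mixed} area of $\Delta$ and its mirror image in the diagonal. For the parallelogram spanned by $(2k,k)$ and $(1,0)$, both this bound and the bound of \cite{LRZ} are at least $3k^2$, while Theorem \ref{thm:2} gives $O(k)$. For a rectangle, Theorem \ref{thm:2} recovers the leading term $4mn$ of \cite{LRZ}.

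\item[(iv)] For the curves $w=R_1(z)$ and $z=R_2(w)$, with $R_1,R_2$ rational, $\tau$ counts the excess multiplicities of the fixed points of $R_2\circ R_1$. A linear bound then follows from Fatou's theorem that every parabolic basin contains a critical value. Theorem \ref{thm:3} extends this to arbitrary curves, where there is no map to iterate.
\end{itemize}

The estimates are strongest for curves of large degree and bounded topology, such as those produced by iteration.

\begin{cor}\label{cor:1}
Let $f$ be a polynomial automorphism of $\CC^2$ of degree $d\geq2$, and let $C,C'\subset\CC^2$ be smooth irreducible algebraic curves. Then, as $k\to\infty$,
\begin{itemize}
\item[i)] $f^k(C)\cap\RR^2$ has $O(d^k)$ isolated points;
\item[ii)] the total tangency of $f^k(C)$ and $C'$ in $\CC^2$ is $O(d^{k/2})$, as long as $f^k(C)\neq C'$.
\end{itemize}
\end{cor}

\begin{proof}
In dimension two $\deg f^{-1}=\deg f$, so $\deg f^j(C)\leq d^{|j|}\deg C$ for all $j\in\mathbb Z$. The genus of $f^j(C)$ and its number of branches at infinity do not depend on $j$, so its closure in $\PP^2$ has bounded $b_1$. Theorem \ref{thm:1} gives i). For ii), note that $f$ preserves intersection multiplicities, and apply Theorem \ref{thm:3} to $f^{\lceil k/2\rceil}(C)$ and $f^{-\lfloor k/2\rfloor}(C')$.
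\end{proof}

For a complex H\'enon map, B\'ezout's theorem gives $O(d^{2k})$ in i) and $O(d^k)$ in ii). Thus both bounds are replaced by their square roots. The same proof applies to automorphisms of projective surfaces with dynamical degree $\lambda>1$, with $\lambda$ in place of $d$.

Our last theorem is the source of all the upper bounds, and it needs a definition. Let $W$ be a closed connected oriented Riemannian four-manifold. A \emph{surface with negative singularities} is a compact set $S\subset W$ with the following two properties.
\begin{itemize}
\item Off a finite set, $S$ is a smooth connected oriented embedded surface.
\item Near each exceptional point $x$, some \emph{orientation-reversing} chart with values in $\CC^2$ takes $S$ to a reduced complex curve. The branches either all carry the complex orientation or all carry the opposite one.
\end{itemize}
Let $r_x$ be the number of branches and $\delta_x$ the delta invariant of this curve germ, and put
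$$\gamma(S)=\sum_x(\delta_x-r_x+1).$$
The genus $g(S)$ is that of the closed surface obtained by separating the branches, and $S\cdot S$ is the self-intersection number of the homology class of $S$.

\begin{thm}\label{thm:4}
There is a constant $c$, depending only on $W$ and its metric, such that every surface with negative singularities satisfies
$$S\cdot S+2\gamma(S)\leq 2g(S)+c\Area(S).$$
In particular, $|S\cdot S|\leq 2g(S)+c\Area(S)$ for every smoothly embedded closed connected oriented surface.
\end{thm}

\noindent{\it Remark.}
\begin{itemize}
\item[(a)] The second statement follows from the first, applied to both orientations of $W$. No complex, symplectic or gauge-theoretic hypothesis is made on $W$.
\item[(b)] The area cannot be replaced by a norm of the homology class. In the connected sum of two copies of $S^2\times S^2$, every primitive class is represented by an embedded sphere \cite{Wall}.
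\end{itemize}

The idea of counting real points by mapping $C$ into $X/\sigma$ and smoothing the double points is taken from \cite{LRZ}. The new step is Theorem \ref{thm:4}, which takes the place of the Thom conjecture. Its proof, in Section \ref{sec:top}, combines Rudolph's slice-Bennequin inequality \cite{Ru} with an averaging argument in the manner of Federer and Fleming \cite{FF}. Inequalities of Bennequin type were used to bound the genus in Stein handlebodies in \cite{AM,LM}.

\section{Proofs of Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}}\label{sec:proofs}

In this section we assume Theorem \ref{thm:4}. The letter $c$ denotes constants that depend only on the ambient surface and may change from line to line. We use the Fubini--Study metric on $X$, so the area of a curve is proportional to its degree.

Let $C$ be an irreducible curve of geometric genus $g$. Define $\gamma(C)$ by the sum above, taken over the singular points of $C$. Since $C$ arises from its normalization by identifying finitely many points,
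\begin{equation}\label{eq:b1}
b_1(C)=2g+\sum_x(r_x-1).
\end{equation}
The genus formula reads $C\cdot C+K_X\cdot C=2g-2+2\sum\delta_x$. Integrating a smooth form that represents $K_X$ gives $|K_X\cdot C|\leq c\deg C$. Hence
\begin{equation}\label{eq:adj}
C\cdot C-2\gamma(C)+2g=2b_1(C)-2-K_X\cdot C\leq 2b_1(C)+c\deg C .
\end{equation}

We shall use two local operations. The first is \emph{tubing}. Suppose that in a chart two sheets of an oriented surface are given by $v=0$ and $v=u^\mu$, with $\mu\geq1$, and that the projection to the $u$-line orients them oppositely. Remove the part $|u|<\epsilon$ from both, insert the annulus
$$\{(u,tu^\mu):\ |u|=\epsilon,\ 0\leq t\leq1\},$$
and round the corners. This removes the intersection point and lowers the Euler characteristic of the normalization by $2$. It preserves the orientation and the homology class, and it changes the area by as little as we please. Every transversal double point, of either sign, has this form with $\mu=1$ in a suitable smooth chart.

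The second is a \emph{local translation} by a small vector $b$. In a holomorphic coordinate ball, this is the diffeomorphism $u\mapsto u+\rho(u)b$, where $\rho$ is a cutoff function equal to $1$ near the center.

\begin{lemma}\label{lem:translate}
Let $A,A'$ be reduced curve germs at $0\in\CC^2$ without a common component. For all small $b$ outside a proper analytic subset of a ball about $0$, the curves $A+b$ and $A'$ meet near $0$ only at points where both are smooth, and they meet transversally.
\end{lemma}

\begin{proof}
Let $G,G'$ be reduced equations of $A,A'$. The map $A\times A'\to\CC^2$, $(u,v)\mapsto v-u$, is finite, since the origin is isolated in its fiber. The vectors $b$ to be excluded form the image of the analytic set $\{dG_u\wedge dG'_v=0\}$. This image is analytic by the finite mapping theorem, and it has measure zero by Sard's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

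The irreducible components $C_i$ of $C$ meet in finite sets, so $\sum b_1(C_i)\leq b_1(C)$. We may therefore assume that $C$ is irreducible, of genus $g$.

\smallskip
\noindent\textbf{Case 1.} Let $\sigma C=C$. By the Harnack--Klein inequality, the real part of the normalization has at most $g+1$ components. A real point of $C$ outside its image lies on at least two branches. By \eqref{eq:b1}, $b_0(C\cap\RR X)\leq b_1(C)+1$.

\smallskip
\noindent\textbf{Case 2.} Let $\sigma C\neq C$. Then $C\cap\sigma C$ is finite. Let $N$ be the number of real points of $C$.

\begin{lemma}\label{lem:generic}
By arbitrarily small local translations, $C$ can be moved to a surface $C_1$ with the following properties.
\begin{itemize}
\item[i)] $C_1$ is a complex curve near its singular points, and these have the same types as those of $C$.
\item[ii)] $C_1$ and $\sigma C_1$ meet in exactly $C\cdot\sigma C$ points. Near each of them both are smooth complex curves, and they are transversal.
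\item[iii)] $C_1$ has $N_1\geq N$ real points.
\end{itemize}
\end{lemma}

\begin{proof}
Choose small disjoint coordinate balls centered at the points of $C\cap\sigma C$. We take them permuted by $\sigma$, with $\sigma$ acting as complex conjugation of the coordinates. After small local translations in these balls, i) holds, and $C_1$ meets $\sigma C_1$ only near the centers.

For a pair of non-real centers $x,\sigma x$, translate $C$ near $x$ by a vector given by Lemma \ref{lem:translate}, and leave it fixed near $\sigma x$.

Near a real center, translate $C$ by $ia$ with $a\in\RR^2$. Then $\sigma C$ is translated by $-ia$. A proper analytic subset of a ball meets $i\RR^2$ in a nowhere dense set, so the conclusion of Lemma \ref{lem:translate} holds for a dense set of small $a$. The translated curve has a real point if $-a$ is a value of the map $\operatorname{Im}:C\to\RR^2$.

We claim that this map has rank two at points arbitrarily near the center. Otherwise the tangent lines of a branch would all have real slope. The slope is holomorphic, so it would be constant. The branch would then be a line with real direction through a real point, and $\sigma C=C$, a contradiction.

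Hence there are open sets of arbitrarily small $a$ that produce a real point, and we choose $a$ in one of them. This gives iii). Finally, all intersections of $C_1$ and $\sigma C_1$ are transversal intersections of complex curves, so their number is $C\cdot\sigma C$.
\end{proof}

The involution $\sigma$ preserves the orientation of $X$. In an invariant tubular neighborhood of $\RR X$ it acts by $(u,v)\mapsto(u,-v)$, with $u\in\RR^2$ and $v\in\CC$. Hence $W=X/\sigma$ is a closed smooth four-manifold, and the quotient map $\pi:X\to W$ is smooth, of the local form $(u,v)\mapsto(u,v^2)$ along $\RR X$. We orient $W$ so that $\pi$ \emph{reverses} the orientation off $\RR X$, and we fix a metric on $W$.

Consider $\pi(C_1)$. At a real point $x$ of $C_1$, the kernel of $d\pi$ is the $(-1)$-eigenspace of $d\sigma$. If the complex line $T_xC_1$ contained a nonzero vector of this space, it would be invariant under $d\sigma$, contrary to ii). So $\pi$ is an immersion on the smooth part of $C_1$.

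Two distinct points of $C_1$ have the same image exactly when they form a conjugate pair in $C_1\cap\sigma C_1$. Thus $\pi(C_1)$ has $(C\cdot\sigma C-N_1)/2$ transversal double points. Its remaining singular points are the images of those of $C_1$. They are negative singularities, since by ii) they lie off $\RR X$ and on one sheet only.

Tubing the double points, we get a surface $S\subset W$ with negative singularities such that
$$2g(S)=2g+C\cdot\sigma C-N_1,\qquad \gamma(S)=\gamma(C),\qquad \Area(S)\leq c\deg C .$$
The last estimate holds because $\pi$ is Lipschitz.

It remains to compute $S\cdot S$. Since $\sigma$ is antiholomorphic, $\sigma_*[C]=-[\sigma C]$. The pull-back under $\pi$ of the Poincar\'e dual of $[S]=\pi_*[C]$ is therefore dual, up to sign, to $[C]-[\sigma C]$. As $\pi$ has degree $-2$,
$$-2\,S\cdot S=(C-\sigma C)^2=2\,C\cdot C-2\,C\cdot\sigma C .$$
Theorem \ref{thm:4} now reads
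$$C\cdot\sigma C-C\cdot C+2\gamma(C)\leq 2g+C\cdot\sigma C-N_1+c\deg C .$$
The term $C\cdot\sigma C$ cancels, and \eqref{eq:adj} gives $N\leq N_1\leq 2b_1(C)+c\deg C$. \qed

\subsection{Proof of the upper bound in Theorem \ref{thm:2}}

When polynomials are multiplied, their Newton polygons add. Under this addition, width and height are additive and area is superadditive. An isolated zero of a product is an isolated zero of a factor. So we may assume that $F$ is irreducible and is not a monomial.

Let $C\subset\PP^1\times\PP^1$ be the curve $F=0$. It has bidegree $(n,m)$ and degree $n+m$ in the Segre embedding. Let $g$ be its geometric genus. We claim that
\begin{equation}\label{eq:baker}
g+\sum_{x\in(\CC^*)^2}\delta_x\leq\Area(\Delta).
\end{equation}
If $\Delta$ is a segment, then $F$ is a binomial and the left side is zero. Otherwise, the closure of $C\cap(\CC^*)^2$ in the toric surface of $\Delta$ has arithmetic genus equal to the number of interior lattice points of $\Delta$ \cite{Kh}. This number is at least the left side of \eqref{eq:baker}, and by Pick's formula it is at most the right side.

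At most $2(n+m)$ branches of $C$ are centered on the four lines $z=0,\infty$ and $w=0,\infty$. Since $r_x-1\leq\delta_x$, \eqref{eq:b1} and \eqref{eq:baker} give
$$b_1(C)\leq 2\Area(\Delta)+2(n+m).$$
Now apply Theorem \ref{thm:1} with $\sigma(z,w)=(\ol w,\ol z)$. \qed

\subsection{Proof of Theorem \ref{thm:3}}

We may assume that $C$ and $C'$ meet. Let $g,g'$ be their geometric genera, and let $\tau=\tau(C,C')$. At each common point that is singular on one of the curves, translate $C$ locally as in Lemma \ref{lem:translate}. The curves now meet only at smooth points, and the number of these points is $\nu=C\cdot C'-\tau\geq1$.

Let $W$ be $X$ with the opposite orientation. Give $C$ its complex orientation and $C'$ the opposite one. Near each common point there are holomorphic coordinates in which the two curves are $v=0$ and $v=u^\mu$. So each common point is removed by a single tube, whatever its multiplicity.

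The result is a surface $S\subset W$ with negative singularities, for which
\begin{gather*}
S\cdot S=-(C-C')^2,\qquad g(S)=g+g'+\nu-1,\\
\gamma(S)=\gamma(C)+\gamma(C'),\qquad \Area(S)\leq c\,(\deg C+\deg C').
\end{gather*}
In Theorem \ref{thm:4} the term $2\,C\cdot C'$ occurs on both sides. What remains gives
$$2\tau\leq\big(C\cdot C-2\gamma(C)+2g\big)+\big(C'\cdot C'-2\gamma(C')+2g'\big)+c\,(\deg C+\deg C'),$$
and \eqref{eq:adj} finishes the proof. \qed

\subsection{A remark on harmonic polynomials}

Theorem \ref{thm:1} explains where the zeros of $h=p_n+\ol{q_m}$, $n>m\geq1$, come from. They are the parameters of the real points of the plane curve
$$C:\ z\mapsto(p_n(z),q_m(z)),\qquad\text{where }\ \sigma(u,v)=(-\ol v,-\ol u).$$
The closure of $C$ is a rational curve of degree at most $n$ with one branch at infinity, so its first Betti number comes entirely from self-intersections. In particular, \emph{if $z\mapsto(p_n(z),q_m(z))$ is injective, then $h$ has at most $cn$ zeros}, with an absolute constant $c$, however large $m$ is.

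Now let $h$ be \emph{regular}, that is, with nonzero Jacobian at its zeros. Its zeros then survive small perturbations. After adding a small multiple of $z$ to $q_m$, the polynomials
$$\frac{p_n(s)-p_n(t)}{s-t}\qquad\text{and}\qquad\frac{q_m(s)-q_m(t)}{s-t}$$
are coprime. The parametrization is then generically injective, and B\'ezout's theorem gives
$$2\sum(r_x-1)\leq\sum r_x(r_x-1)\leq(n-1)(m-1).$$
After adding a small constant to $p_n$, no self-intersection of $C$ is real. By Theorem \ref{thm:1}, a regular $h$ has at most $mn+cn$ zeros.

\section{Surfaces in four-manifolds: Proof of Theorem \ref{thm:4}}\label{sec:top}

For a braid $\beta$ with $s$ strands and exponent sum $e$, put $\slk(\beta)=e-s$. We need the following result \cite{Ru}, which is a consequence of the work of Kronheimer and Mrowka.

\begin{thm-others}[Rudolph]
Let $G\subset B^4$ be a compact oriented surface, smoothly and properly embedded, without closed components. If $\partial G$ is the closure of a braid $\beta$, then $\slk(\beta)\leq-\chi(G)$.
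\end{thm-others}

The plan is to cut $S$ down to a surface in the four-ball by removing $O(\Area(S))$ discs. The number $S\cdot S$ will reappear as the exponent sum of the boundary, with an error of the same order.

Fix a smooth triangulation of $W$, and let $Y$ be its two-skeleton. We say that $S$ is in \emph{general position} if it misses the one-skeleton, its singular points miss $Y$, and it is transversal to the triangles.

\begin{lemma}\label{lem:crofton}
There is a constant $c_1$ such that every $S$ is ambient isotopic to a surface in general position that meets $Y$ in at most $c_1\Area(S)$ points.
\end{lemma}

\begin{proof}
Choose vector fields $V_1,\dots,V_l$ that span every tangent space of $W$. For $t$ in a small cube $T\subset\RR^l$ centered at $0$, let $\phi_t$ be the composition of their flows for the times $t_1,\dots,t_l$. For each $x$ the map $t\mapsto\phi_t(x)$ is a submersion. By the transversality theorem, $\phi_t(S)$ is in general position for almost every $t$.

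By compactness, after shrinking $T$, we can cover $W$ by finitely many open sets $U$ such that, for each $U$ and each triangle $\Theta$, one of two things happens. Either $\phi_t(U)$ misses $\Theta$ for all $t\in T$, or the following hold.
\begin{itemize}
\item On a neighborhood of all the sets $\phi_t(U)$, the triangle $\Theta$ lies in the zero set of a submersion $H$ to $\RR^2$.
\item For some indices $i,j$, the derivative of $H(\phi_t(x))$ with respect to $(t_i,t_j)$ stays close to a fixed invertible matrix on $U\times T$.
\end{itemize}
In the second case, fix the other coordinates of $t$. The equation $H(\phi_t(x))=0$ has at most one solution $(t_i,t_j)=\psi(x)$, and the derivative of $\psi$ is uniformly bounded. By the area formula,
$$\iint\#\{x\in S\cap U:\ \psi(x)=(t_i,t_j)\}\,dt_i\,dt_j\leq \mathrm{const}\cdot\Area(S).$$
Integrate over the other coordinates, and sum over $U$ and $\Theta$. The mean of $\#(\phi_t(S)\cap Y)$ over $T$ is then at most a constant times $\Area(S)$, which proves the lemma.
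\end{proof}

From now on $S$ is in general position and meets $Y$ in $k\leq c_1\Area(S)$ points. The metric plays no further role.

The triangulation gives a handle decomposition of $W$, with a handle of index $j$ for each simplex of dimension $4-j$. The handles of index $3$ and $4$ form a regular neighborhood of the one-skeleton, and the cocores of the $2$-handles lie in the triangles. We fix this decomposition once and for all.

The surface $S$ misses a thin neighborhood of the one-skeleton, and it meets a thin neighborhood of $Y$ in $k$ normal discs. Expanding these neighborhoods by an ambient isotopy, we may assume that $S$ misses the handles of index $3$ and $4$, and that it meets the $2$-handles in $k$ parallel copies of their cores.

The union $W_1$ of the handles of index $0$ and $1$ is a boundary connected sum of copies of $S^1\times B^3$. As in the dotted circle notation of Kirby calculus \cite[\S5.4]{GS}, we identify $W_1$ with $B^4$ minus a neighborhood of some standard discs. The $2$-handles are then attached along a fixed framed link
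$$K=K_1\cup\dots\cup K_\ell\subset S^3 .$$
Thus $S$ may be regarded as a surface in the manifold $W'$ obtained by attaching $2$-handles to $B^4$ along $K$. It has the same neighborhood in $W'$ as in $W$, so $S\cdot S$ is unchanged.

Put $G_0=S\cap B^4$. Its boundary consists of $k$ parallel copies of the knots $K_j$, taken with their framings and with various orientations. Orient $K_j$ so that the algebraic number $d_j$ of its copies is nonnegative. Then $\sum d_j\leq k$. The intersection form of $W'$ is the linking matrix $(\lambda_{ij})$ of $K$, with the framings on the diagonal \cite[\S4.5]{GS}, so
\begin{equation}\label{eq:SS}
S\cdot S=\sum_{i,j}\lambda_{ij}d_id_j .
\end{equation}

In a meridian disc of $K_j$, join pairs of oppositely oriented copies by disjoint arcs that avoid the other copies. Attach the corresponding annuli to $G_0$ in a collar of the ball. This does not change the Euler characteristic. We obtain a connected oriented surface $G_1\subset B^4$ with the same singular points as $S$. Its boundary $L_1$, possibly empty, consists of $d_j$ coherently oriented copies of each $K_j$.

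\begin{lemma}\label{lem:cable}
There is a constant $c_2$, depending only on the framed link $K$, such that $L_1$ is the closure of a braid $\beta_1$ with $\slk(\beta_1)\geq S\cdot S-c_2k$.
\end{lemma}

\begin{proof}
For each of the finitely many orientations of $K$, fix a presentation of $K$ as a closed braid. Suppose that $K_j$ occupies $s_j$ strands, and that its framing exceeds its writhe by $t_j$. To obtain $L_1$, replace each strand of $K_j$ by $d_j$ parallel strands and insert $t_j$ full twists in them.

The resulting braid $\beta_1$ has $\sum s_jd_j$ strands. A full twist on $d_j$ strands has exponent sum $d_j(d_j-1)$, so the exponent sum of $\beta_1$ is
$$\sum_{i\neq j}\lambda_{ij}d_id_j+\sum_j(\lambda_{jj}-t_j)d_j^2+\sum_jt_jd_j(d_j-1)=\sum_{i,j}\lambda_{ij}d_id_j-\sum_jt_jd_j .$$
By \eqref{eq:SS}, $\slk(\beta_1)=S\cdot S-\sum(s_j+t_j)d_j$.
\end{proof}

Next we remove the singular points. Take small balls around them and around one smooth point $y\in G_1$. The smooth part of $G_1$ is connected, so we can join the ball around $y$ to each of the other balls by disjoint arcs \emph{lying on $G_1$}. The union $B$ of the balls and of thin neighborhoods of these arcs is a four-ball.

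In the normalization of $G_1$, the preimage of $B$ consists of
\begin{equation}\label{eq:discs}
1+\sum_x(r_x-1)
\end{equation}
disjoint discs, because one branch at each singular point has been joined to the disc around $y$. Let $L_2=G_1\cap\partial B$, where $\partial B$ is oriented as the boundary of the \emph{complement} of $B$.

\begin{lemma}\label{lem:link}
The link $L_2$ is the closure of a braid $\beta_2$ with
$$\slk(\beta_2)=-1+\sum_x(2\delta_x-r_x+1).$$
\end{lemma}

\begin{proof}
The chart at a singular point $x$ reverses the orientation, and so does viewing a small sphere from outside. Hence $x$ contributes the usual link of a complex curve germ, possibly with all its components reversed.

Let the germ have degree $s$ over the first coordinate axis, and let $\mu_x$ be its Milnor number. Its link is a closed braid on $s$ strands, whose exponent sum is the order of vanishing of the discriminant. That order is $\mu_x+s-1$ by Teissier's formula, and $\mu_x=2\delta_x-r_x+1$ by Milnor's; see \cite[Chapter 6]{WallC}. So this braid has $\slk=2\delta_x-r_x$. Reversing all components does not affect $\slk$.

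The link $L_2$ is the connected sum of these links with the unknot around $y$, which is a closed braid with $\slk=-1$. To form the connected sum of two closed braids along chosen components, conjugate the braids so that these components contain the last strand of one and the first strand of the other, and let the braids share that strand. The exponent sums add, and the number of strands is one less than the sum. Thus each singular point raises $\slk$ by $2\delta_x-r_x+1$.
\end{proof}

Now we finish the proof of Theorem \ref{thm:4}. Join $B$ to $S^3$ by an arc that misses $G_1$. Remove from $B^4$ the interior of $B$ and a thin neighborhood of this arc. What is left is again a four-ball.

In it, the rest of $G_1$ is a smooth connected properly embedded surface $G$, whose boundary is the split union of $L_1$ and $L_2$. This boundary is nonempty, and it is the closure of $\beta_1$ and $\beta_2$ placed side by side.

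The surface $G$ was obtained from the normalization of $S$ by removing $k$ discs, attaching annuli, and removing the discs counted in \eqref{eq:discs}. Therefore
$$-\chi(G)=2g(S)-1+k+\sum_x(r_x-1).$$
Rudolph's theorem, with Lemmas \ref{lem:cable} and \ref{lem:link}, gives
$$S\cdot S-c_2k-1+\sum_x(2\delta_x-r_x+1)\leq 2g(S)-1+k+\sum_x(r_x-1).$$
In other words,
$$S\cdot S+2\gamma(S)\leq 2g(S)+(c_2+1)k .$$
Since $k\leq c_1\Area(S)$, the theorem follows. \qed

\section{Construction of polynomials with many zeros}\label{sec:examples}

We first prove the lower bound in Theorem \ref{thm:2}, by interpolation. The point that needs care is that the prescribed zeros must be isolated.

\begin{lemma}\label{lem:jets}
Let $V$ be a linear space of polynomials in $z,w$ of degree at most $D$, with $\dim V\geq D+2$. Then the map $F\mapsto(F,F_z,F_w)$ from $V$ to $\CC^3$ is onto at a generic point of $\CC^2$.
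\end{lemma}

\begin{proof}
If not, the rational map to projective space defined by $V$ has rank at most one. It is not constant, so its image is a curve. A generic line is then mapped onto a dense subset of this curve. Hence no nonzero element of $V$ vanishes on that line, and $\dim V\leq D+1$.
\end{proof}

Translate $\Delta$ so that it lies in the first quadrant and touches both axes, and put $D=n+m$. Let $V$ be the space of polynomials supported in $\Delta$. By Pick's formula, $L=\dim V\geq\Area(\Delta)+1$. Put $s=L-D-1$; we may assume $s\geq1$.

For points $x_1,\dots,x_s\in\CC^2$, consider the $s+2$ functionals
$$F(x_1),\ \dots,\ F(x_s),\ F_z(x_i),\ F_w(x_i).$$
The elements of $V$ that vanish at $s-1$ generic points form a space of dimension $D+2$. By Lemma \ref{lem:jets}, for each $i$ these functionals are linearly independent on $V$ for a nonempty Zariski open set of $s$-tuples. The set $\{w=\ol z\}$ is Zariski dense, so we can achieve this for all $i$ at once with $x_i=(z_i,\ol{z_i})$ and $z_i\neq0$.

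On the subspace of $V$ where $F(x_1)=\dots=F(x_s)=0$, each of the Jacobians
$$|F_z(x_i)|^2-|F_w(x_i)|^2$$
is then a nonzero real quadratic form. For a generic $F$ in this subspace, $z_1,\dots,z_s$ are therefore nondegenerate zeros of $F(z,\ol z)$. They survive a small perturbation that makes the Newton polygon exactly $\Delta$. Thus
$$Z_\Delta\geq s\geq\Area(\Delta)-(n+m),$$
and the proof of Theorem \ref{thm:2} is complete.

\medskip
Finally, we show that the leading constants are optimal, using an example from \cite{LRZ}. Let $A$ and $B$ be real polynomials of degree $m$ with simple roots, those of $B$ in $(0,1)$ and those of $A$ in $(1,\infty)$. Put
$$F(z,w)=z^kA(zw)+B(zw).$$
The Newton polygon of $F$ is a parallelogram of area $km$, width $k+m$ and height $m$. The function $F(z,\ol z)$ has $k$ zeros on each circle $|z|^2=t$ for which
$$t^{k/2}|A(t)|=|B(t)|,$$
and it has no other zeros. For large $k$, this equation has two solutions near each root of $A$ and two near each root of $B$, and it has finitely many solutions in all. Hence $F(z,\ol z)$ has at least $4km$ isolated zeros.

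Taking $m$ large and then $k$ much larger, we see that the factor $4$ in Theorem \ref{thm:2} cannot be lowered, whatever the constant $c$. A factor smaller than $2$ in Theorem \ref{thm:1} would give a factor smaller than $4$ in Theorem \ref{thm:2}, so the factor $2$ cannot be lowered either.

\end{document}
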